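\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{prob}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Spheres with few short closed geodesics]{Nearly round spheres with few short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C22, 58E10, 52A20, 44A12}
\keywords{closed geodesic, pinched sphere, convex hypersurface, X-ray transform}

\begin{abstract}
By a 1983 theorem of Ballmann, Thorbergsson and Ziller, a quarter-pinched $n$-sphere has at least $n+2^{\lfloor\log_2n\rfloor}-1$ short closed geodesics, and at least $n(n+1)/2$ if they are nondegenerate. We show that the second bound fails without nondegeneracy in every dimension $n\ge3$. For $n\ge4$ we construct convex hypersurfaces arbitrarily close to the unit sphere with exactly $2n-1$ short closed geodesics, and on the $3$-sphere we construct nearly round metrics with exactly four. Thus the first bound is sharp if $n=3$ or $n$ is a power of two.
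\end{abstract}

\maketitle

\section{Introduction}

\subsection{Short closed geodesics}
The theorem of Lusternik and Schnirelmann \cite{LS}, for a complete proof of which see \cite{Grayson}, gives three simple closed geodesics on every Riemannian $2$-sphere. Morse \cite{Morse} found the model for higher dimensions: given $L>2\pi$, on an $n$-dimensional ellipsoid whose semi-axes are distinct and close enough to $1$, the only prime closed geodesics of length at most $L$ are the $n(n+1)/2$ principal ellipses. Some bound on the length is natural in such a count, since for $n\geq3$ a generic metric on the sphere has infinitely many simple closed geodesics \cite{Rademacher}.

Lower bounds for the number of short closed geodesics go back to Al'ber \cite{Alber}; their history is told in \cite{Taimanov}. The following theorem is proved in \cite{BTZ}, and related results were obtained by Hingston \cite{Hingston}. Here and below,
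\[
N(n)=n+2^{\lfloor\log_2n\rfloor}-1,\qquad\text{so that}\qquad \tfrac{3n-1}{2}\le N(n)\le 2n-1 .
\]

\begin{thm}[Ballmann, Thorbergsson and Ziller, 1983]\label{thm:BTZ}
A metric on $\Sph^n$ with sectional curvatures in $[\delta,1]$, where $\delta>\frac14$, has at least $N(n)$ simple closed geodesics with lengths in $[2\pi,2\pi/\sqrt\delta]$. If all closed geodesics of length at most $4\pi$ are nondegenerate, it has at least $n(n+1)/2$ of them.
\end{thm}

\subsection{The degenerate case}
The ellipsoids show that the second bound is optimal. For $n=2$ the two bounds agree, but for $n\ge3$ they leave a gap, which raises two questions.

\begin{prob}\label{prob1}
Does every quarter-pinched, or at least every nearly round, $n$-sphere have $n(n+1)/2$ short closed geodesics?
\end{prob}

\begin{prob}\label{prob2}
Is the bound $N(n)$ attained for some $n\ge3$?
\end{prob}

Near the round metric, short closed geodesics are the critical points of a function on the Grassmannian of great circles. That this manifold carries functions with few critical points is not new. The merging technique of Takens \cite{Takens} gives one with $2n-1$, and an example with four for $n=3$ is, to our recollection, due to Milnor. Such functions lead to examples among reversible \emph{Finsler} metrics (cf.\ Ziller \cite{Ziller}), because any function is the first variation of length under some Finsler perturbation. A Riemannian perturbation, however, is a tensor field on a manifold of dimension $n$, whereas the Grassmannian has dimension $2n-2$. Its first variation is therefore very special; in the conformal case it satisfies ultrahyperbolic equations of the type found by John \cite{John}, and the local modifications of Takens are not available. We know of no earlier Riemannian example with fewer short closed geodesics than the ellipsoid.

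\subsection{Basic concepts}
We denote by $g_0$ the round metric of the unit sphere $\Sph^n\subset\R^{n+1}$. Closed geodesics differing only in parametrization or orientation are identified, and a closed geodesic is \emph{prime} if it is not an iterate of a shorter one.

Let $\G$ be the Grassmannian of $2$-dimensional linear subspaces of $\R^{n+1}$, which we call planes. For $P\in\G$ we put $\gamma_P=P\cap\Sph^n$, and identify $T_P\G$ with $\Hom(P,P^\perp)$. The \emph{X-ray transform} of a smooth function $f$ on $\Sph^n$, and its differential, are given by
\begin{equation}\label{eq:X}
Xf(P)=\int_{\gamma_P}f\,ds,\qquad d(Xf)(P)J=\int_{\gamma_P}df_u(Ju)\,ds(u).
\end{equation}

Let $D$ be the closed unit ball of a Euclidean space, and let $K$ be $\G$ or a finite disjoint union of compact coordinate boxes. A \emph{family} on $K$ is a smooth function $(\lambda,P)\mapsto\Phi_\lambda(P)$ on $D\times K$. We call it \emph{$m$-persistent} if every family sufficiently $C^\infty$-close to it has a member with exactly $m$ critical points in $K$. By definition, this is an open condition.

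\subsection{Main result}
\begin{thm}\label{thm:main}
Let $L\ge4\pi$ be arbitrary.
\begin{itemize}
\item[(i)] For every $n\ge4$ there are origin-symmetric convex bodies in $\R^{n+1}$, with polynomial radial functions arbitrarily $C^\infty$-close to $1$, whose boundaries have exactly $2n-1$ prime closed geodesics of length at most $L$.
\item[(ii)] There are Riemannian metrics on $\Sph^3$, arbitrarily $C^\infty$-close to $g_0$, with exactly four prime closed geodesics of length at most $L$.
\end{itemize}
In both cases these geodesics are simple, and their lengths are close to $2\pi$.
\end{thm}

\begin{rem}
After rescaling, these metrics satisfy the curvature hypothesis of Theorem~\ref{thm:BTZ} with $\delta$ arbitrarily close to $1$. So the answer to Problem~\ref{prob1} is negative for every $n\ge3$. Since $N(3)=4$ and $N(2^k)=2^{k+1}-1$, the answer to Problem~\ref{prob2} is affirmative for $n=3$ and for every power of two. In the other dimensions we determine the least number of short closed geodesics only up to a factor smaller than $\frac43$.
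\end{rem}

In Section~\ref{sec:construction} we construct a $(2n-1)$-persistent family of X-ray transforms. In Section~\ref{sec:proof} we deduce (i) from it, and prove (ii) by an explicit example.

\section{The construction of an X-ray transform with $2n-1$ critical points}\label{sec:construction}

Throughout this section $n\ge4$. Our goal is the following.

\begin{prop}\label{prop:main}
There are smooth functions $f_\lambda$ on $\Sph^n$, depending affinely on $\lambda\in D$, such that the family $Xf_\lambda$ is $(2n-1)$-persistent on $\G$.
\end{prop}

We start from a quadratic form whose transform has $n(n+1)/2$ critical points on only $2n-1$ levels. Four levels contain a single critical point. On each of the other $2n-5$ levels we join the critical points by a curve $\Gamma_l$, and merge them by a perturbation concentrated near an arc in $\Sph^n$. The main difficulty is that this perturbation also affects great circles far from $\Gamma_l$.

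Let $\mathcal C\subset\G$ be the union of the four points and the curves $\Gamma_l$. The functions $f_\lambda$ will depend on two scales $\kappa,\eps\in(0,1]$, and we show that
\begin{itemize}
\item[(A)] for fixed $\kappa$, all critical points of $Xf_\lambda$ approach $\mathcal C$ as $\eps\to0$, uniformly in $\lambda$;
\item[(B)] $\mathcal C$ has a fixed neighborhood in which, for small $\eps$, the critical points of $Xf_\lambda$ are the four points, which are nondegenerate, and interior points of certain thin boxes around the curves $\Gamma_l$;
\item[(C)] after rescaling, the restriction of $Xf_\lambda$ to these boxes converges to a $(2n-5)$-persistent family as $(\kappa,\eps)\to(0,0)$.
\end{itemize}

\subsection{Two auxiliary lemmas}
The first lemma is a standard finite determinacy argument.

\begin{lem}\label{lem:persistent}
Let $\Phi$ be a family on $K$ such that $\Phi_0$ has exactly $m$ critical points, all in the interior of $K$. Assume that each degenerate one is the origin of coordinates $(v,v')$ in which $\partial_{v'}\Phi_0(v,0)=0$, the matrix $\partial^2_{v'}\Phi_0(0,0)$ is invertible, and
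\[
\Phi_0(v,0)=\Phi_0(0,0)+\Omega(v)+O(|v|^{r+2}),
\]
where $\Omega$ is a form of degree $r+1\ge3$ whose gradient vanishes only at $0$. Here $r$ and $\Omega$ may depend on the point. Assign to $\lambda$ the Taylor coefficients of orders $1,\dots,r$ of $v\mapsto\Phi_\lambda(v,0)$ at all these points. If this map is a submersion at $\lambda=0$, then $\Phi$ is $m$-persistent.
\end{lem}

\begin{proof}
Let $\Psi$ be close to $\Phi$ and let $\lambda$ be small. Near a degenerate point, solve $\partial_{v'}\Psi_\lambda=0$ for $v'$ and substitute the solution into $\Psi_\lambda$. We obtain a function $\bar\Psi_\lambda(v)$ whose critical points correspond to those of $\Psi_\lambda$. The functions $\bar\Phi_\lambda(v)$ and $\Phi_\lambda(v,0)$ agree to first order in $\lambda$ at $\lambda=0$. Hence the coefficient map formed from the functions $\bar\Phi_\lambda$ vanishes at $0$ and is a submersion there. The corresponding map for $\Psi$ therefore has a zero $\lambda$, which tends to $0$ as $\Psi\to\Phi$. For this $\lambda$,
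\[
\nabla\bar\Psi_\lambda(v)=\nabla\Omega(v)+o(1)|v|^r+O(|v|^{r+1}).
\]
As $|\nabla\Omega(v)|\ge c|v|^r$ for some $c>0$, there is exactly one critical point in a fixed neighborhood of each degenerate point. The nondegenerate points persist, and by compactness no other critical points appear.
\end{proof}

The second lemma is an explicit version of the merging of saddles in \cite{Takens}. We fix an even smooth function $\beta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$.

\begin{lem}\label{lem:model}
Let $r\ge2$, $x_k=2k-r-1$ for $1\le k\le r$, and $p(x)=\prod_k(x-x_k)$. There is a compactly supported smooth function $\psi$ on $\R^2$ such that $p(x)y+\psi(x,y)$ has no critical point other than the origin, and equals $y\prod_k(x-x_ky)$ near the origin.
\end{lem}

\begin{proof}
Let $\sigma$ be odd, smooth and nondecreasing, with $\sigma(y)=y$ near $0$ and $\sigma(y)=1$ for $y\ge2$. Put $G(x,y)=y\prod_k(x-x_k\sigma(y))$. The set of the $x_k$ is symmetric about $0$, so $G=p(x)y$ for $|y|\ge2$. On the line $y=0$ we have $G_y=x^r$. For $y\ne0$, use the coordinates $(s,y)$ with $s=x/\sigma(y)$. Then $G=y\sigma^rp(s)$ has no critical point, because $(y\sigma^r)'\ne0$ and the zeros of $p$ are simple.

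Now set $\psi=\beta(x/R_0)(G-p(x)y)$. Since $\psi_y=O(|x|^{r-1})$ uniformly in $y$ and $R_0$, we have $p(x)+\psi_y\neq0$ for $|x|\ge R_0$ if $R_0$ is large.
\end{proof}

\subsection{The initial function and the arcs}
Let $e_0,\dots,e_n$ be the standard basis, and define $A$ by $Ae_i=ie_i$. Let $F_0$ be the transform of $u\mapsto\langle Au,u\rangle/\pi$. If $u,v$ is an orthonormal basis of $P$, then
\begin{equation}\label{eq:F0}
F_0(P)=\langle Au,u\rangle+\langle Av,v\rangle,\qquad dF_0(P)J=2\langle Au,Ju\rangle+2\langle Av,Jv\rangle.
\end{equation}
The critical points of $F_0$ are the planes $P_{ij}=\lin(e_i,e_j)$, $i<j$. The Hessian at $P_{ij}$ has the eigenvalues $2(k-i)$ and $2(k-j)$, $k\ne i,j$. Thus $P_{ij}$ is nondegenerate, with value $i+j$ and index $i+j-1$.

For $1\le l\le2n-1$ we set
\[
\mu_l=\tfrac l2+\tfrac14,\quad A_l=A-\mu_lI,\quad B_l=A_l^{-1},\quad H_l=\{u\in\Sph^n:\langle B_lu,u\rangle=0\}.
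\]
Note that $A$ may be replaced by $A_l$ in the formula for $dF_0$. The set $H_l$ is a smooth hypersurface with normal vector $B_lu$, and its normal great circle at $u$ lies in the plane $\nu_l(u)=\lin(u,B_lu)$. Let $h_l(u)=F_0(\nu_l(u))$.

For $u\in H_l$ and $\zeta\in T_uH_l$, let $P(u,\zeta)$ be spanned by $u$ and $B_lu/|B_lu|+\zeta$. Then $(u,\zeta)$ are local coordinates on $\G$, and \eqref{eq:F0} gives
\begin{equation}\label{eq:split}
F_0(P(u,\zeta))=h_l(u)+\frac{b_u(\zeta)}{1+|\zeta|^2},\quad h_l(u)=\langle Au,u\rangle+\mu_l,\quad b_u(\zeta)=\langle A_l\zeta,\zeta\rangle .
\end{equation}
The form $b_u$ is nondegenerate on $T_uH_l$. Indeed, a vector in its kernel can be written as $\zeta=\alpha_1B_lu+\alpha_2B_l^2u$. The condition $\zeta\perp u$ gives $\alpha_2=0$, and then $\zeta\perp B_lu$ gives $\alpha_1=0$. Consequently $u$ is critical for $h_l$ exactly if $\nu_l(u)$ is critical for $F_0$, and in this case $u$ is nondegenerate.

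If $i<j$ and $i+j=l$, then $i<\mu_l<j$, and we put
\[
u_{ij}=\frac{\sqrt{\mu_l-i}\;e_i+\sqrt{j-\mu_l}\;e_j}{\sqrt{j-i}} .
\]
Let $E_l$ be the span of these vectors. They have disjoint supports, lie in $H_l$, and satisfy $h_l(u_{ij})=l$ and $\nu_l(u_{ij})=P_{ij}$. It follows that $B_lE_l\perp E_l$, and that $E_l\cap\Sph^n$ lies in the level set $\{h_l=l\}$ of $H_l$. The set
\[
\Sigma_l=\{u+B_lv: u,v\in E_l\text{ are linearly dependent}\}
\]
is algebraic, and contains $\nu_l(u)$ for all unit vectors $u\in E_l$. Finally, define the vector field $W_l$ on $\G$ by letting $W_l(P)u$ be the orthogonal projection of $B_lu$ to $P^\perp$.

\begin{lem}\label{lem:algebra}\
\begin{itemize}
\item[(a)] If $l\ne l'$, then $\Sigma_l\cap E_{l'}=\{0\}$. No plane meets four of the spaces $E_l$ nontrivially.
\item[(b)] If $P\subset E_l$, then $dF_0(P)W_l(P)=4$.
\item[(c)] Let $u\in H_l\cap P$ and $\xi\in T_uH_l$. If $dF_0(P)J=\langle\xi,Ju\rangle$ for all $J\in T_P\G$, then $P=\nu_l(u)$.
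\end{itemize}
\end{lem}

\begin{proof}
The support of a nonzero vector of $E_l$ has even cardinality, and its least and greatest elements add up to $l$. A nonzero vector of $\Sigma_l$ has the form $(sI+tB_l)u$ with $u\in E_l$, so its support is that of $u$ with at most one index removed. This proves the first claim of (a). On the nonzero vectors of a plane, the least element of the support is constant outside one line, and so is the greatest. Their sum thus takes at most three values, which proves the second claim.

In (b) we have $W_l(P)=B_l|_P$, and the claim follows from \eqref{eq:F0}.

For (c), let $u,v$ be an orthonormal basis of $P$. Using the maps $J$ with $Ju=0$, we find that $A_lv=\alpha_1u+\alpha_2v$. The inner product with $B_lu$ gives $\alpha_2\langle v,B_lu\rangle=0$. If $\alpha_2=0$, then $v=\alpha_1B_lu$, as claimed. Otherwise $B_lu\perp P$, and the choice $Ju=B_lu$, $Jv=0$ gives $2=0$.
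\end{proof}

For $l\in\{1,2,2n-2,2n-1\}$ the space $E_l$ is a line and $\Sigma_l$ is a critical plane of $F_0$. We call these four planes \emph{exceptional}.

Let $3\le l\le2n-3$. Then $r=\dim E_l\ge2$. List the vectors $u_{ij}\in E_l$ as $u^1,\dots,u^r$, and take $x_k$, $p$, $\psi$ from Lemma~\ref{lem:model}. Choose $R$ so that the nodes $x_k$ and the support of $\psi$ lie in $\{|x|<R-1\}$. We suppress the dependence of these objects on $l$. Let $\Lambda_k$ be the Lagrange polynomials of the nodes, and put
\[
\tilde c(x)=\sum_k\Lambda_k(x)u^k,\qquad c_l(x)=\tilde c(x)/|\tilde c(x)|,\qquad |x|\le R .
\]
As $\sum\Lambda_k=1$ and $\sum x_k\Lambda_k=x$, this is an embedded analytic arc in an open hemisphere. It lies in $\{h_l=l\}$, and $c_l(x_k)=u^k$. If $r\geq3$, it is not contained in a great circle.

If $r=2$, we bend the arc to achieve the last property. The conditions $u\in H_l$ and $h_l(u)=l$ are linear equations in the squares of the coordinates:
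\begin{equation}\label{eq:squares}
\sum_i\frac{u_i^2}{i-\mu_l}=0,\qquad\sum_i(i+\mu_l-l)u_i^2=0 .
\end{equation}
The $i$th column of this system is proportional to $(1,(i-\mu_l)(i+\mu_l-l))$, so any three columns span $\R^2$. Since $n\ge4$, there is an index $j$ outside the supports of $u^1$ and $u^2$. The linear system thus has a solution $(a_i)$ with $a_j=1$, supported on $j$ and these two supports. For small $\theta\geq 0$, redefine the nonzero coordinates of $\tilde c$ by
\[
\tilde c_j=\theta\Lambda_1\Lambda_2,\qquad \tilde c_i=\Lambda_k\sqrt{(u^k_i)^2+\theta^2a_i\Lambda_{3-k}^2}\quad\text{if }u^k_i\ne0 .
\]
Then \eqref{eq:squares} holds, and the new arc has all the properties listed above. For $\theta>0$ it is not contained in a great circle, and as $\theta\to0$ it converges smoothly to the old arc.

In every case, $\nu_l(c_l(x))$ can be a critical plane of $F_0$ only if all but one of the numbers $\Lambda_k(x)$ vanish, that is, only at the nodes. Since the critical points of $h_l$ are nondegenerate,
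\[
\nabla h_l(c_l(x))=p(x)\,\xi(x),
\]
where $\xi$ is a smooth nowhere zero vector field along $c_l$, tangent to $H_l$ and orthogonal to $c_l'$.

Let $\Gamma_l=\{\nu_l(c_l(x)):|x|\le R\}$, and let $\mathcal C$ consist of the sets $\Gamma_l$ and the exceptional planes. Let $\mathcal S_l$ be the compact set of the planes whose great circle passes through two points of $c_l$ or is tangent to $c_l$. We call a point $u=c_l(x)$ of $\gamma_P$ \emph{active} if $\xi(x)\perp P$. Let $\Theta(P)\subset T_P^*\G$ be spanned by the covectors $J\mapsto\langle\xi(x),Ju\rangle$ of the active points of $\gamma_P$ on all the arcs. As we shall see, $\Theta(P)$ contains the limiting effect of our perturbation at $P$. The next lemma makes this effect harmless.

\begin{lem}\label{lem:generic}
We can choose $\theta>0$ and a smooth function $f^*$ on $\Sph^n$ such that, with $F=Xf^*$, the following hold.
\begin{itemize}
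\item[(a)] We have $\Gamma_l\cap\mathcal S_l=\emptyset$. The circles of $\Gamma_l\cup\mathcal S_l$ miss the arcs $c_{l'}$ with $l'\ne l$, and the exceptional circles miss all the arcs.
\item[(b)] $F=F_0$ in a neighborhood of $\mathcal C$.
\item[(c)] $dF(P)W_l(P)>0$ for all $P\in\mathcal S_l$.
\item[(d)] If $P\notin\mathcal C\cup\bigcup_l\mathcal S_l$, then $dF(P)\notin\Theta(P)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Sigma=\bigcup_{l=1}^{2n-1}\Sigma_l$, and let $\mathcal B$ be the compact set of the planes that meet two of the spaces $E_l$ nontrivially. A plane contained in $\Sigma$ lies in one of the algebraic sets $\Sigma_l$. So, by Lemma~\ref{lem:algebra}(a), no $P\in\mathcal B$ is contained in $\Sigma$.

Given $P\in\mathcal B$ and $0\neq J\in T_P\G$, pick $u_0\in\gamma_P\setminus\Sigma$ with $Ju_0\ne0$. If $f$ is the product of $\langle\cdot,Ju_0\rangle$ and a nonnegative bump function with small support around $u_0$, then $d(Xf)(P)J>0$ by \eqref{eq:X}. By compactness there is a finite-dimensional space $\mathcal V$ of smooth functions, supported away from $\Sigma$, such that
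\[
\mathcal V\to T_P^*\G,\qquad f\mapsto d(Xf)(P)
\]
is surjective for all $P$ in an open neighborhood $\mathcal B'$ of $\mathcal B$.

For $\theta=0$, statement (a) holds by Lemma~\ref{lem:algebra}(a), and (c) holds for $F_0$ by Lemma~\ref{lem:algebra}(b). In addition, points of different arcs are linearly independent, no great circle meets four arcs, the circles meeting two arcs belong to $\mathcal B'$, and the circles of $\mathcal C$ miss the supports of the functions in $\mathcal V$. All these properties are open, and we fix $\theta>0$ so small that they still hold.

We take $f^*(u)=\langle Au,u\rangle/\pi+f(u)$ with a small $f\in\mathcal V$. Then (c) holds, and $F=F_0$ on an open neighborhood $U_0$ of $\mathcal C$ independent of $f$. It remains to prove (d). The plane $P$ in (d) has $k\le3$ active points, lying on different arcs.

Let $k\le1$. Then $dF_0(P)\notin\Theta(P)$, by Lemma~\ref{lem:algebra}(c) and because $\mathcal C$ contains all critical points of $F_0$. This settles the case $P\in U_0$. The planes $P\notin U_0$ form a compact set on which $dF_0\neq0$. The pairs $(u,P)$ with $P\notin U_0$ and $u$ active also form a compact set, on which $dF_0(P)$ and the covector of $u$ are continuous and linearly independent. So (d) holds for all small $f$.

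Let $k\in\{2,3\}$, and fix $k$ arcs. The $k$-tuples of their points that lie on a common great circle are covered by countably many smooth surfaces. For $k=2$ this is trivial. For $k=3$ these tuples form the zero set of an analytic function of three variables, which is not identically zero because no arc lies in a great circle. On such a surface $S$, let $P(s)$ be the plane spanned by the first two points; we may assume that $P(s)\in\mathcal B'$. Let $u_i(s)$ be the projection of the $i$th point to $P(s)$, and let $\xi_i(s)$ be the value of $\xi$ at the $i$th point. By the choice of $\mathcal V$, the solutions $(f,s,\alpha)\in\mathcal V\times S\times\R^k$ of
\[
d(F_0+Xf)(P(s))J=\sum_{i=1}^k\alpha_i\langle\xi_i(s),Ju_i(s)\rangle\quad\text{for all }J
\]
form a manifold of dimension $\dim\mathcal V+2+k-(2n-2)<\dim\mathcal V$. Its projection to $\mathcal V$ has measure zero. Hence (d) holds for almost every small $f\in\mathcal V$.
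\end{proof}

\subsection{Construction of $f_\lambda$}
We first choose coordinates adapted to the arcs.

\begin{lem}\label{lem:coordinates}
There are coordinates $w=(x,y,z)\in\R\times\R\times\R^{n-3}$ on a neighborhood of $c_l$ in $H_l$ such that $c_l(x)=(x,0,0)$, $\nabla y=\xi$ along $c_l$, and
\[
h_l=l+p(x)y+q_x(z)+O(y^2+|y||z|+|z|^3),
\]
where $q_x$ is a smooth path of nondegenerate quadratic forms.
\end{lem}

\begin{proof}
Any tubular coordinates with $\nabla y=\xi$ along $c_l$ give such an expansion, with possibly degenerate forms $\tilde q_x$. Since $p'(x_k)\ne0$, the Hessian of $h_l$ at a node is equivalent to the direct sum of $\tilde q_{x_k}$ and a form of signature $(1,1)$. So $\tilde q_{x_k}$ is nondegenerate. By \eqref{eq:split}, its index is $l-2$ minus the index of $b_{c_l(x_k)}$. This does not depend on $k$, since $b$ is nondegenerate along the whole arc.

The nondegenerate forms of a given index form a connected open set. So there is a smooth path $q_x$ of such forms with $q_{x_k}=\tilde q_{x_k}$ for all $k$. Now replace $y$ by the smooth function $y+(\tilde q_x(z)-q_x(z))/p(x)$.
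\end{proof}

We extend $w$ as a constant along the normal geodesics of $H_l$, and let $t$ be the signed distance from $H_l$, increasing in the direction of $B_lu$. Then $(w,t)$ are coordinates on a neighborhood of $c_l$ in $\Sph^n$. We express $\zeta\in T_wH_l$ in the coordinate frame, and write $b_x$ for $b_{c_l(x)}$.

Let $\beta_1$ be a smooth function supported in the unit ball of $\R^{n-1}$ and equal to $1$ near the origin. The parameter $\lambda\in D$ has one coordinate $\lambda^l_{ij}$ for each $3\le l\le2n-3$ and each monomial $x^iY^j$ with $1\le i+j\le \dim E_l$. Define
\begin{align*}
\varphi^l_\lambda(x,Y,Z)&=\beta(|Z|/R_1)\,\psi(x,Y)+\beta_1(x,Y,Z)\sum_{i,j}\lambda^l_{ij}x^iY^j,\\
\Phi^l_\lambda(x,Y,Z,\Xi)&=p(x)Y+q_x(Z)+b_x(\Xi)+\varphi^l_\lambda(x,Y,Z),
\end{align*}
where $|x|\le R$, $Y\in\R$, $Z\in\R^{n-3}$ and $\Xi\in\R^{n-1}$. We fix $R_1$ so large that $\partial_Z\Phi^l_0\ne0$ for $|Z|\ge R_1$; this is possible since $q_x$ is nondegenerate and $\partial_Z\varphi_0^l=O(1/R_1)$. A critical point of $\Phi_0^l$ then has $Z=0$ and $\Xi=0$, and by Lemma~\ref{lem:model} it is the origin.

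Lemma~\ref{lem:persistent} applies with $v=(x,Y)$, $v'=(Z,\Xi)$ and $\Omega=Y\prod_k(x-x_kY)$. It shows that for every $C>0$, the families $\Phi^l$ together form a $(2n-5)$-persistent family on the disjoint union of the boxes
\[
K_l=\{|x|\le R,\ |Y|\le C,\ |Z|\le C,\ |\Xi|\le C\}.
\]

Finally, let $\chi$ be a smooth function supported in $[-1,1]$ with integral $1$, and let $S_\eps(x,Y,Z)=(x,\eps^2Y,\eps Z)$. For small $\eps$ we define
\begin{equation}\label{eq:f}
f^l_\lambda(w,t)=\frac\eps\kappa\,\chi\Big(\frac t{\kappa\eps}\Big)\,\varphi^l_\lambda(S_\eps^{-1}w),\qquad f_\lambda=f^*+\sum_{l=3}^{2n-3}f^l_\lambda ,
\end{equation}
where $f^l_\lambda$ is extended by zero to $\Sph^n$.

\subsection{Proof of property (A)}
Fix $\kappa$. The following estimates are uniform in $\lambda$. On the support of $f^l_\lambda$ we have $y=O(\eps^2)$ and $|z|,|t|=O(\eps)$. Moreover,
\begin{equation}\label{eq:df}
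f^l_\lambda=O(\eps),\qquad \partial_yf^l_\lambda=O(1/\eps),\qquad df^l_\lambda=\partial_yf^l_\lambda\,dy+O(1).
\end{equation}
Suppose that (A) fails. Then, along a sequence $\eps\to0$ and with suitable $\lambda=\lambda(\eps)$, there are critical points $P_\eps$ of $Xf_\lambda$ converging to some $P\notin\mathcal C$.

First assume that $P\in\mathcal S_l$. By Lemma~\ref{lem:generic}(a), $Xf_\lambda=F+Xf^l_\lambda$ near $P$ for small $\eps$. Along a great circle $u(s)$,
\[
W_lu=V(u)-\langle B_lu,\dot u\rangle\dot u,\qquad\text{where}\quad V(u)=B_lu-\langle B_lu,u\rangle u .
\]
Insert this into \eqref{eq:X} for $f^l_\lambda$. After an integration by parts, the second term contributes $O(\eps)$. The field $V$ is normal to $H_l$ along $H_l$, so $dy(V)=O(|t|)$, and $df^l_\lambda(V)$ is bounded by \eqref{eq:df}. The arc $c_l$ is analytic and lies in no great circle, so it meets $\gamma_P$ in a finite set. Hence the length of the part of $\gamma_{P_\eps}$ in the support of $f^l_\lambda$ tends to $0$. It follows that $d(Xf^l_\lambda)(P_\eps)W_l(P_\eps)\to0$, and so $dF(P)W_l(P)=0$. This contradicts Lemma~\ref{lem:generic}(c).

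Now assume that $P$ lies in no $\mathcal S_l$. Then $\gamma_P$ meets each arc at most once, and is not tangent to it. If it misses $c_l$, then $Xf^l_\lambda=0$ near $P$ for small $\eps$. If it meets $c_l$ at $u$, then one of the coordinates of $(y,z,t)$ has nonzero derivative along $\gamma_P$ at $u$. So $\gamma_{P_\eps}$ meets the support of $f^l_\lambda$ in a set of length $O(\eps)$, which shrinks to $u$. If $u$ is not active, then $y$ is such a coordinate, and the length is $O(\eps^2)$.

By \eqref{eq:X} and \eqref{eq:df}, in a local trivialization of $T\G$ we obtain
\[
d(Xf^l_\lambda)(P_\eps)J=\Big(\int_{\gamma_{P_\eps}}\partial_yf^l_\lambda\,ds\Big)\langle\xi,Ju\rangle+o(1)|J| .
\]
The integral is bounded, and it tends to $0$ if $u$ is not active. Passing to a subsequence, we conclude that $dF(P)\in\Theta(P)$. This contradicts Lemma~\ref{lem:generic}(d), and (A) is proved.

\subsection{Proof of properties (B) and (C)}
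By Lemma~\ref{lem:generic}(a),(b), we have $Xf_\lambda=F_0$ in a fixed neighborhood of each exceptional plane if $\eps$ is small. So we only have to consider the curves $\Gamma_l$, which are pairwise disjoint by Lemma~\ref{lem:generic}(a).

Each circle of $\Gamma_l$ meets $c_l$ exactly once and misses the other arcs. Therefore $(w,\zeta)$ are coordinates on a neighborhood $U_l$ of $\Gamma_l$. If $U_l$ is small enough, it has three further properties for all small $\eps$. First, $Xf_\lambda=F_0+Xf^l_\lambda$ on $U_l$. Second, the only critical points of $F_0$ in $U_l$ are the points $w=(x_k,0,0)$, $\zeta=0$. Third, a circle of $U_l$ can meet the support of $f^l_\lambda$ only in a short piece through the point $(w,0)$.

This piece is a graph $t\mapsto(w(t),t)$, and $w(t)-w$ vanishes if $t=0$ or $\zeta=0$. Hence
\[
w(t)=w+tM(w,\zeta,t)\zeta,\qquad ds=\omega(w,\zeta,t)\,dt,
\]
with a smooth matrix $M$ and a smooth function $\omega$ satisfying $\omega(w,0,t)=1$. Substituting $t=\kappa\eps T$, we get
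\begin{equation}\label{eq:local}
Xf^l_\lambda(w,\zeta)=\eps^2\int_{-1}^1\chi(T)\,\varphi^l_\lambda\big(S_\eps^{-1}(w+\kappa\eps TM\zeta)\big)\,\omega\,dT,
\end{equation}
where $M$ and $\omega$ are evaluated at $(w,\zeta,\kappa\eps T)$.

In the rest of the proof, the constants are independent of $\kappa$, $\eps$ and $\lambda$. Since $\|S_\eps^{-1}\|=\eps^{-2}$, formula \eqref{eq:local} gives $\partial_\zeta Xf^l_\lambda=O(\eps)$. On the other hand, by \eqref{eq:split} we have $|\partial_\zeta F_0|\ge c|\zeta|$ on $U_l$ for some $c>0$, if $U_l$ is small. Thus every critical point of $Xf_\lambda$ in $U_l$ satisfies $\zeta=O(\eps)$, and so $w(t)-w=O(\eps^2)$ for $|t|\le\eps$.

If the circle of this critical point meets the support of $f^l_\lambda$, it follows that $|x|<R$, $y=O(\eps^2)$ and $z=O(\eps)$. If it does not, then the point is critical for $F_0$, and the same estimates hold. Hence, for a suitable constant $C$, all these critical points lie in the interior of the image of $K_l$ under
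\[
(x,Y,Z,\Xi)\mapsto(w,\zeta)=(S_\eps(x,Y,Z),\eps\Xi).
\]
This proves (B).

By \eqref{eq:split} and Lemma~\ref{lem:coordinates}, in the new variables $\eps^{-2}(F_0-l)$ converges to $p(x)Y+q_x(Z)+b_x(\Xi)$ in $C^\infty(K_l)$ as $\eps\to0$. By \eqref{eq:local},
\[
\eps^{-2}Xf^l_\lambda=\int_{-1}^1\chi(T)\,\varphi^l_\lambda\big((x,Y,Z)+\kappa T\,(\eps^2S_\eps^{-1})M\,\Xi\big)\,\omega\,dT .
\]
The matrix $\eps^2S_\eps^{-1}$ is polynomial in $\eps$. So the right-hand side is smooth in all variables up to $\kappa=\eps=0$, where it equals $\varphi^l_\lambda(x,Y,Z)$. Thus $\eps^{-2}(Xf_\lambda-l)\to\Phi^l_\lambda$ in $C^\infty(D\times K_l)$ as $(\kappa,\eps)\to(0,0)$, which proves (C).

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Choose first $\kappa$ and then $\eps$ sufficiently small, and let $K\subset\G$ be the union of the images of the boxes $K_l$. Since persistence is an open condition, (C) shows that $Xf_\lambda$ is $(2n-5)$-persistent on $K$. By (A) and (B), for every $\lambda\in D$ the only critical points outside the interior of $K$ are the four nondegenerate exceptional ones. By compactness, every member of a sufficiently close family has exactly four critical points outside $K$. Hence some member has exactly $2n-1$ critical points in $\G$.
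\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{From persistent families to metrics}
We use the classical reduction for a perturbed manifold of periodic orbits (cf.\ \cite{Bottkol,Weinstein,Ziller}), and include the argument in the form we need.

\begin{lem}\label{lem:reduction}
Let $g_{\tau,\lambda}$ be metrics on $\Sph^n$ depending smoothly on a small real $\tau$ and on $\lambda\in D$, with $g_{0,\lambda}=g_0$. Assume that the family
\[
\Phi_\lambda(P)=\frac12\int_{\gamma_P}\partial_\tau g_{\tau,\lambda}\big|_{\tau=0}(\dot\gamma_P,\dot\gamma_P)\,ds
\]
is $m$-persistent on $\G$, and let $L>2\pi$. Then for every sufficiently small $\tau\ne0$ there is $\lambda\in D$ such that $g_{\tau,\lambda}$ has exactly $m$ prime closed geodesics of length at most $L$. They are $C^1$-close to great circles.
\end{lem}

\begin{proof}
Fix $k\ge1$. A small map $\sigma$ from the $k$-fold cover of $\gamma_P$ to $P^\perp$ determines the closed curve $(u+\sigma)/|u+\sigma|$. This curve is a geodesic exactly if the Euler--Lagrange expression $\mathcal E(\sigma)$ of its length vanishes. For $\tau=0$ we have $\mathcal E(0)=0$, and the linearization of $\mathcal E:C^2\to C^0$ is $\sigma\mapsto-\sigma''-\sigma$. Its kernel is $T_P\G=\Hom(P,P^\perp)$, and its range is the $L^2$-orthogonal complement of the kernel.

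By the implicit function theorem, for small $\tau$ there is a unique small $\sigma\perp T_P\G$ with $\mathcal E(\sigma)\in T_P\G$, and it depends smoothly on $(\tau,\lambda,P)$. By uniqueness, the solution for $k$ is the lift of the solution for $k=1$. Let $\gamma^*_P$ be the curve obtained for $k=1$, and let $\ell_{\tau,\lambda}(P)$ be its length.

Write the curves $\gamma^*_{P'}$, for $P'$ near $P$, as graphs over $\gamma_P$, and differentiate with respect to $P'$ at $P$. The resulting variations of $\sigma$ form a space close to $T_P\G$. Hence $\mathcal E(\sigma)\in T_P\G$ is orthogonal to all of them only if it vanishes. Thus $\gamma_P^*$ is a geodesic exactly if $P$ is a critical point of $\ell_{\tau,\lambda}$.

Conversely, for small $\tau$ every closed geodesic of length at most $L$ is $C^2$-close to a $k$-fold great circle with $1\le k\le L/2\pi$. This follows from the continuous dependence of geodesics on the metric and a uniform lower bound on the injectivity radius. By the implicit function theorem, there is a unique nearby plane $P$ over which the geodesic is the graph of a map $\sigma\perp T_P\G$. It is then the $k$th iterate of $\gamma^*_P$. So the prime closed geodesics of length at most $L$ correspond bijectively to the critical points of $\ell_{\tau,\lambda}$.

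Since great circles are geodesics of $g_0$, the family $(\ell_{\tau,\lambda}-2\pi)/\tau$ converges to $\Phi_\lambda$ in $C^\infty(D\times\G)$ as $\tau\to0$. The lemma now follows from persistence.
\end{proof}

\subsection{The proof of (i) of Theorem~\ref{thm:main}}
Let $f_\lambda$ be as in Proposition~\ref{prop:main}. Replacing it by its even part does not change $Xf_\lambda$. The family is determined by finitely many functions, and persistence is an open condition. So, by approximation, we may assume that every $f_\lambda$ is an even polynomial.

For small $\tau$, the radial function $1+\tau f_\lambda$ defines an origin-symmetric convex body. In radial parametrization, the metric of its boundary is
\[
g_{\tau,\lambda}=(1+\tau f_\lambda)^2g_0+\tau^2df_\lambda\otimes df_\lambda .
\]
The associated family in Lemma~\ref{lem:reduction} is $\Phi_\lambda=Xf_\lambda$, and (i) follows.

\subsection{The proof of (ii) of Theorem~\ref{thm:main}}
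Let $n=3$. Decompose $\Lambda^2\R^4$ into its self-dual and anti-self-dual parts. With suitably normalized coordinates $(x,y)\in\R^3\times\R^3$, the unit decomposable bivectors form $\Sph^2\times\Sph^2$, and $\G=(\Sph^2\times\Sph^2)/\{\pm1\}$. In this subsection $e_1,e_2,e_3$ is the standard basis of $\R^3$. Put $\alpha=1/\sqrt2$, and consider the quadratic form
\[
Q(x,y)=\alpha(x_1^2-x_2^2)+2x_3(y_3-x_1-x_2).
\]

\begin{lem}\label{lem:Q}
The function $Q$ has exactly four critical points on $\G$. Two are nondegenerate, and the other two have the local form required in Lemma~\ref{lem:persistent}, with $r=2$.
\end{lem}

\begin{proof}
The point $(x,y)$ is critical if and only if $x_3=0$ or $y=\pm e_3$, and for some $\mu\in\R$
\[
(\alpha-\mu)x_1=x_3,\qquad-(\alpha+\mu)x_2=x_3,\qquad y_3-x_1-x_2=\mu x_3 .
\]
If $x_3=0$, then up to sign we obtain the two points $(e_1,e_3)$ and $(e_2,e_3)$.

If $x_3\ne0$, we may assume that $y=e_3$. Then $\Delta=\alpha^2-\mu^2\ne0$. The first two equations express $x_1$ and $x_2$ by $x_3$, and the third becomes $\mu(\Delta+2)x_3=\Delta$. The condition $|x|=1$ reads
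\[
\mu^2(\Delta+2)^2=\Delta^2+1+2\mu^2,\qquad\text{that is,}\qquad(\mu^2-\tfrac12)^2(\mu^2-5)=0 .
\]
So $\mu=\pm\sqrt5$, and each sign gives one point. At these points the Hessian splits into an $x$-block and a $y$-block. The $y$-block is definite since $x_3\ne0$. The $x$-block is the restriction of $2(Q(x,0)-\mu|x|^2)$ to the tangent plane. It is definite since $Q(x,0)$ has the eigenvalues $0$ and $\pm\sqrt{5/2}$.

Near $(e_1,e_3)$, use the coordinates $x_2,x_3,y_1,y_2$. Up to terms of order at least four,
\[
Q=\alpha-\alpha(\sqrt2x_2+x_3)^2+x_3(x_2^2+x_3^2-y_1^2-y_2^2).
\]
Let $v=(x_3,y_1,y_2)$. The equation $\partial_{x_2}Q=0$ has a solution $x_2=\phi(v)=-x_3/\sqrt2+O(|v|^2)$. With $v'=x_2-\phi(v)$ we obtain the required form, where
\[
\Omega(v)=x_3\big(\tfrac32x_3^2-y_1^2-y_2^2\big).
\]
The gradient of this cubic vanishes only at $0$. Finally, the map $x\mapsto(x_2,x_1,-x_3)$ changes the sign of $Q$ and interchanges the two degenerate points.
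\end{proof}

Let $P_1,P_2$ be the degenerate critical points. For $i=1,2$ choose a smooth function $\rho_i\ge0$ on $\Sph^3$ that is positive somewhere on $\gamma_{P_i}$ and vanishes near the other circle. Let $\lambda=(Q_1,Q_2)$ run over the unit ball of the space of pairs of quadratic forms on $\Lambda^2\R^4$. For $v\in T_u\Sph^3$ put
\[
g_{\tau,\lambda}(v,v)=|v|^2+\tau\big(Q+\rho_1(u)Q_1+\rho_2(u)Q_2\big)(u\wedge v).
\]
This is a Riemannian metric for small $\tau$. The bivector $u\wedge\dot u$ is constant along a great circle, so the family in Lemma~\ref{lem:reduction} is
\[
\Phi_\lambda=\pi Q+\tfrac12Q_1\,X\rho_1+\tfrac12Q_2\,X\rho_2 .
\]

In the affine chart $\Hom(P_i,P_i^\perp)$ of $\G$, the Pl\"ucker coordinates include $1$ and the four matrix entries. Thus the forms $Q_i$ give all polynomials of degree at most two, divided by a fixed positive function. Moreover, $X\rho_i$ is positive at $P_i$ and vanishes near the other point. Hence the $2$-jets of $\partial_\lambda\Phi$ at $P_1$ and $P_2$ can be prescribed arbitrarily and independently. By Lemmas~\ref{lem:persistent} and \ref{lem:Q}, the family $\Phi$ is $4$-persistent, and Lemma~\ref{lem:reduction} gives (ii).

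In both (i) and (ii) the geodesics are $C^1$-close to great circles, so they are simple and their lengths are close to $2\pi$. This completes the proof of Theorem~\ref{thm:main}.

\section{Additional remarks}

\begin{rem}
The metrics $e^{2\tau f_\lambda}g_0$ also have first variation $Xf_\lambda$. Hence for $n\ge4$ the number $2n-1$ is attained in the conformal class of the round metric as well.
\end{rem}

\begin{rem}
The metrics in (i) are invariant under the antipodal map. By the uniqueness in the proof of Lemma~\ref{lem:reduction}, so is each curve $\gamma^*_P$. Thus for $n\geq4$ there are nearly round metrics on $\R P^n$ with exactly $2n-1$ closed geodesics of length less than $3\pi/2$.
\end{rem}

We close with two questions that remain open here. The first is the exact minimum number of short closed geodesics when $n\ge5$ is not a power of two. For $n=5$, Theorems~\ref{thm:BTZ} and \ref{thm:main} leave the values $8$ and $9$. The second is whether the minimum $4$ for $n=3$ is attained by the boundary of a convex body in $\R^4$.

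\end{document}
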